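\documentclass[english]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,geometry,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\ve}{\varepsilon}
\newcommand{\Id}{\mathbf{I}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Fr}{\mathrm{F}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}

\begin{document}

\title{Width-independent covering SDP:\\
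Almost-linear time on graphs via self-consistent stochastic probes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Semidefinite programs with a packing constraint $\sum_i w_iC_i\preceq\Id$ can be solved to relative accuracy in a number of iterations that does not depend on the width. The corresponding question for a covering constraint $\sum_i w_iC_i\succeq B$ has remained open. We show that the covering problem reduces to polylogarithmically many linear solves and constant-factor solves of its own rank-one case, which is a form of $\ell_\infty$ regression. For graph Laplacians this settles the question: we obtain $(1+\ve)$-approximations in time $m^{1+o(1)}$, up to factors polynomial in $1/\ve$ and in the logarithm of the input range. Examples include the fastest mixing Markov process and maximum variance unfolding. For general matrices we obtain an algorithm using $\tilde O(m^{1/3})$ linear solves, independent of the width $\kappa$, and another using $\tilde O(\sqrt\kappa)$ matrix-vector products. We also show that polylogarithmically many linear solves suffice in general if and only if they suffice for the regression problem. The method adapts the Gaussian probes and mirror descent of stochastic density functional theory. Its main new ingredient is a proof that weights optimized self-consistently against a few probes remain accurate for the full density matrix.
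\end{abstract}

\section{Introduction}\label{sec:intro}

A positive semidefinite program (SDP) asks for weights $w_i\ge0$ on given positive semidefinite matrices $C_1,\ldots,C_m$, subject to a spectral constraint on $C(w)=\sum_iw_iC_i$. A \emph{packing} constraint bounds $C(w)$ from above. This work concerns the \emph{covering} problem
\begin{equation}\label{eq:intro}
\text{maximize }\ \lambda\qquad\text{subject to}\quad C(w)\succeq\lambda B,\quad w\ge0,\quad\textstyle\sum_iw_i\le1,
\end{equation}
where $B\succeq0$. For $B=\Id$ it is the problem of E-optimal design. When the $C_i$ are the Laplacians of the edges of a graph, it includes the fastest mixing Markov process and, by duality, maximum variance unfolding \cite{SBXD}.

The cost of first-order methods for (\ref{eq:intro}) is governed by the \emph{width}, which for $B=\Id$ is $\kappa=\max_i\Vert C_i\Vert/\lambda_\star$, with $\lambda_\star$ the optimal value. At fixed relative accuracy, matrix multiplicative weights \cite{AK,CDST} takes $\tilde O(\kappa)$ iterations of $\tilde O(\sqrt\kappa)$ matrix-vector products each. The width can be large on very simple instances. For the path on $n$ vertices it is of order $n^3$.

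For positive linear programs, the dependence on the width can be removed \cite{LN,Young}. The same is true for packing SDPs \cite{JY,PTZ,ALO}. (The duals of packing SDPs are sometimes also called covering SDPs, but they differ from (\ref{eq:intro}).) For a matrix covering constraint, the width-independent method of \cite{EM} needs a number of iterations that is linear in the dimension. A polylogarithmic bound was announced in \cite{JLLPT}, for the more general mixed packing and covering problem, but its authors later reported an error, and the question is recorded as open in \cite{JLMSST}. To our knowledge it has been open even on graphs. For instance, the method of \cite{LTW} for related graph eigenvalue problems has almost-linear cost per iteration, but its iteration count grows with the inverse of the optimal eigenvalue.

We prove the following results. Here $\tilde O$ hides logarithms and powers of $1/\ve$, where $\ve$ is the relative error.
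\begin{enumerate}
\item On \textbf{graphs}, (\ref{eq:intro}) and its dual can be solved in time $\tilde O(m^{1+o(1)})$, whatever the width (Theorem \ref{thm:graph}). The same method finds the fastest mixing Markov chain of \cite{BDX} to within a factor $2+\ve$ in the spectral gap.
\item For \textbf{general matrices}, (\ref{eq:intro}) needs the same number of linear solves, up to a factor $\tilde O(1)$, as block $\ell_\infty$ regression, which is the case where $B$ has rank one. In particular $\tilde O(m^{1/3})$ solves suffice, independent of the width (Theorem \ref{thm:solves}).
\item With \textbf{matrix-vector products} alone, and $B=\Id$, the cost is $\tilde O(\sqrt\kappa)$ products, in place of $\tilde O(\kappa^{3/2})$ (Theorem \ref{thm:matvec}).
\end{enumerate}
We do not obtain a polylogarithmic bound for general matrices. By the second result, such a bound is equivalent to a polylogarithmic bound for block $\ell_\infty$ regression. Even for scalar $\ell_\infty$ regression, the best bounds known to us have exponent $1/3$ \cite{CKMST,CMMP,JLS}. We also do not treat problems that have a matrix packing constraint in addition to the covering constraint.

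Our starting point is the analysis of stochastic density functional theory by Cai and Lindsey \cite{CL}. They pass a Gaussian probe through the square root of a density matrix, which estimates each entry of the electron density on its own scale. The estimate determines an effective potential, and the errors average out along a mirror descent trajectory whose length is nearly independent of the dimension. Their probe is redrawn after each small change in the potential, so their step size is limited by a bound on the gradient. In (\ref{eq:intro}) the analogous bound is the width. We remove it with three ingredients.
\begin{enumerate}
\item A \textbf{bounded gain matrix}. We run mirror descent on a resolvent of $C(w)$, which is a Fermi-Dirac matrix with spectrum in $[0,1]$. Then $\tilde O(1)$ steps suffice, provided that each step finds good weights for the current density matrix.
\item A \textbf{self-consistent estimator}. Within a step, we hold $\tilde O(1)$ probes fixed and solve for the weights that agree with the estimated density. The weights then depend on the probes, and could in principle serve those few vectors alone. We prove that they do not: the bias is a factor $1+\ve$, for any dimension and width (Lemma \ref{lem:stein}).
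\item A \textbf{reduction to one vector}. The self-consistent equation is solved to high accuracy by $\tilde O(1)$ crude solves of a problem in a single vector. On graphs, that problem reduces to minimum-cost flow.
\end{enumerate}

Several of the tools are borrowed. Matrix mirror descent is due to \cite{TRW,AK}, and Gaussian sketches of its iterates appear in \cite{AK,CDST,Lindsey}. The use of Gaussian integration by parts to measure overfitting goes back to Stein \cite{Stein}; see also \cite{Efron}. The third ingredient follows the iterative refinement method of \cite{AKPS}, which was applied to several coupled vectors in \cite{CY}. The link between rank-one design problems and regression is Elfving's \cite{Elfving}. What is new, to our knowledge, is the bias bound and the reduction built on it.

\subsection{Outline}

Section \ref{sec:prelim} states the problem and the two subroutines that we use. Section \ref{sec:md} gives the algorithm, and Section \ref{sec:est} analyzes its estimator. Section \ref{sec:conv} proves convergence for a fixed target eigenvalue, and Section \ref{sec:search} adds the search for the optimal one. Sections \ref{sec:graph} and \ref{sec:general} apply the reduction to graphs and to general matrices. The appendices contain the remaining proofs.

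\section{Preliminaries}\label{sec:prelim}

Let $B=A_0^\top A_0\neq0$ and $C_i=A_i^\top A_i$, $i=1,\ldots,m$, be $n\times n$ matrices, where $A_0$ has $k$ rows. We assume that $C(\one)\succ0$. It costs nothing to allow several budgets, so we fix a partition of $\{1,\ldots,m\}$ into \textbf{\emph{blocks}} $S_1,\ldots,S_r$ and consider
\begin{equation}\label{eq:opt}
\lambda_\star:=\max\{\lambda\,:\,C(w)\succeq\lambda B,\ w\in\cW\},\qquad
\cW:=\Big\{w\ge0\,:\,\sum_{i\in S_a}w_i\le1\text{ for all }a\Big\}.
\end{equation}
Problem (\ref{eq:intro}) is the case $r=1$.

For $Y\in\R^{n\times s}$, define the \textbf{\emph{density}} $\rho_i(Y):=\Vert A_iY\Vert_\Fr^2$, $i=0,\ldots,m$, and the \textbf{\emph{dual quotient}}
\[
\cR(Y):=\frac{\sum_a\max_{i\in S_a}\rho_i(Y)}{\rho_0(Y)},
\]
which is $+\infty$ if $\rho_0(Y)=0$. Pairing the constraint with $YY^\top$ shows that $\lambda_\star\le\cR(Y)$. An \textbf{\emph{$\ve$-solution}} is a triple $(w,\lambda,Y)$ with
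\[
w\in\cW,\qquad C(w)\succeq\lambda B,\qquad\cR(Y)\le(1+\ve)\lambda.
\]

Throughout, $\ve\in(0,1/100]$ is the accuracy and $\delta\in(0,1/2)$ is the failure probability. We fix
\begin{equation}\label{eq:params}
\zeta:=\frac\ve m,\qquad p:=\Big\lceil\frac{\log(1/\zeta)}{\ve}\Big\rceil,\qquad s:=\Big\lceil\frac{2p}{\ve}\Big\rceil,\qquad T:=\Big\lceil\frac{5\log(2k/\delta)}{\ve^2}\Big\rceil.
\end{equation}
The notation $\tilde O$ hides fixed powers of $\ve^{-1}\log((m+n+k)/\delta)$. We count operations on real numbers. We write $\langle\cdot,\cdot\rangle$ for the Frobenius inner product and $\Vert Y\Vert_M^2=\Tr[Y^\top MY]$.

For $w>0$, define the \textbf{\emph{gain matrix}} $G(w)$ by
\[
M(w):=B+C(w),\qquad G(w):=A_0M(w)^{-1}A_0^\top.
\]

\begin{lem}\label{lem:gain}
We have $0\preceq G(w)\preceq\Id$, and $G$ is matrix convex in $w$. If $w'\ge e^{-\ve}w$, then $G(w')\preceq e^\ve G(w)$. For $c\ge0$, $G(w)\preceq(1+c)^{-1}\Id$ holds if and only if $C(w)\succeq cB$.
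\end{lem}

\begin{proof}
The matrices $G(w)$ and $M(w)^{-1/2}BM(w)^{-1/2}$ have the same nonzero eigenvalues, so $G(w)\preceq t\Id$ is equivalent to $B\preceq tM(w)$. This gives the bounds and the last claim. The other claims hold because inversion is operator convex and order-reversing.
\end{proof}

Our algorithm uses two subroutines. A \textbf{\emph{linear solve}} is the solution of a system in $h_0B+C(h)$, where $h_0\ge0$ and $h>0$. The second subroutine is the following.

\begin{defn}\label{def:oracle}
Given $b\in\R^n$, weights $w\in[\zeta,2]^m$, and thresholds $\theta_a>0$, let
\[
\Vert y\Vert_a:=\max_{i\in S_a}\Vert A_iy\Vert,\qquad
\cD(y):=\Vert y\Vert_{M(w)}^2+\sum_a(\Vert y\Vert_a-\theta_a)_+^2,\qquad
V:=\max_{y\in\R^n}\{b^\top y-\cD(y)\}.
\]
An \emph{$\alpha$-approximate rank-one oracle} returns $y$ with $b^\top y-\cD(y)\ge V/\alpha$. It is only required to succeed when $V\ge\iota$, for a supplied tolerance $\iota>0$.
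\end{defn}

We record three facts about this problem. If $y_\star$ is a maximizer and $V_0:=b^\top M(w)^{-1}b$, then
\begin{equation}\label{eq:Dfacts}
\cD(ty)\le t^2\cD(y)\ \ (0\le t\le1),\qquad\cD(y_\star)\le V,\qquad\zeta V_0/8\le V\le V_0/4.
\end{equation}
The first is immediate. It implies $V\ge t(V+\cD(y_\star))-t^2\cD(y_\star)$, and the second follows on dividing by $1-t$ and letting $t\uparrow1$. The third holds because $\Vert y\Vert_{M(w)}^2\le\cD(y)\le2\zeta^{-1}\Vert y\Vert_{M(w)}^2$.

\section{Mirror descent framework}\label{sec:md}

Until Section \ref{sec:search} we fix the target eigenvalue, and by rescaling $B$ we take it to be $1$. We seek either $Y$ with $\cR(Y)<1$, or $w\in\cW$ with $C(w)\succeq(1-O(\ve))B$. By Lemma \ref{lem:gain}, the latter amounts to $G(w)\preceq(\frac12+O(\ve))\Id$.

\subsection{Algorithm overview}\label{sec:overview}

We smooth the numerator of $\cR$. For $\rho=(\rho_1,\ldots,\rho_m)\ge0$, let
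\[
\Psi(\rho):=\sum_aN_a^2+\zeta\sum_{i=1}^m\rho_i,\qquad x_i:=\sqrt{\rho_i+\zeta},\qquad N_a:=\Big(\sum_{i\in S_a}x_i^{2p}\Big)^{1/(2p)}.
\]
Since $N_a^2$ is the $\ell_p$ norm of $(\rho_i+\zeta)_{i\in S_a}$, the function $\Psi$ is smooth, convex, and increasing. Its gradient at $\rho(Y)$ defines the weights
\begin{equation}\label{eq:weights}
w_i(Y):=\pi_i(Y)+\zeta,\qquad\pi_i(Y):=(x_i/N_a)^{2p-2}\quad(i\in S_a).
\end{equation}
For a matrix of \textbf{\emph{probes}} $Z\in\R^{k\times s}$, define
\[
\Phi_Z(Y):=\tfrac12\rho_0(Y)+\tfrac12\Psi(\rho(Y))-\langle Z,A_0Y\rangle,\qquad Y\in\R^{n\times s}.
\]
This function is strongly convex. Its minimizer $Y(Z)$ is the unique solution of the \textbf{\emph{self-consistent equation}}
\begin{equation}\label{eq:scf}
M(w(Y))\,Y=A_0^\top Z.
\end{equation}
In particular, $A_0Y=G(w(Y))Z$ at the minimizer.

The algorithm performs the following steps for $t=0,\ldots,T-1$.
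\begin{enumerate}
\item Let $X_t:=\exp\big(\ve\sum_{j<t}G(\hat w_j)\big)$. This matrix is never formed.
\item Let $Z_t:=s^{-1/2}X_t^{1/2}\Omega_t$, where $\Omega_t\in\R^{k\times s}$ has fresh independent standard Gaussian entries.
\item Compute an approximation $\hat Y_t$ to $Y_t:=Y(Z_t)$, and set $\hat w_t:=w(\hat Y_t)$.
\end{enumerate}
If $\cR(\hat Y_t)<1$ for some $t$, it returns that $\hat Y_t$. Otherwise it returns $\overline w/(1+3\ve)$, where $\overline w:=\frac1T\sum_t\hat w_t$. The accuracy that we require in the third step is
\begin{equation}\label{eq:acc}
\sum_{i=0}^m|\rho_i(\hat Y_t)-\rho_i(Y_t)|\le\frac{\ve\zeta}{4p}.
\end{equation}

\subsection{Physical interpretation}

Suppose that $B=\Id$. Then $G(w)=(\Id+e^H)^{-1}$ is the Fermi-Dirac matrix of the Hamiltonian $H=\log C(w)$, and the covering constraint says that no level is more than half occupied. Equation (\ref{eq:scf}) is of Hartree type: $\rho(Y)$ is a probe estimate of a density, $\Psi$ is an interaction energy, and $w$ is the potential that it generates. Unlike in \cite{CL}, we converge this equation before we redraw the probes. The weights can therefore change by large factors in one step, which is how the width is avoided.

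\subsection{Elementary facts}\label{sec:elem}

The next two lemmas are proved in Appendix \ref{app:elem}.

\begin{lem}\label{lem:weights}
For any $Y$, write $w=w(Y)$, $\pi=\pi(Y)$, $\rho=\rho(Y)$, and $M=M(w)$.
\begin{enumerate}
\item[(a)] $\sum_{i\in S_a}\pi_i\le m^{1/p}\le e^\ve$. Also $w\in[\zeta,2]^m$ and $w\in(1+3\ve)\cW$.
\item[(b)] $\sum_{i=1}^mw_i\rho_i\ge\sum_a\max_{i\in S_a}\rho_i-\ve$.
\item[(c)] For every direction $\Delta\in\R^{n\times s}$,
\[
\Vert\Delta\Vert_M^2\le\nabla^2\Phi_Z(Y)[\Delta,\Delta]\le\Vert\Delta\Vert_M^2+2(p-1)\sum_{i=1}^m\pi_i\frac{\langle A_iY,A_i\Delta\rangle^2}{\rho_i+\zeta}\le2p\Vert\Delta\Vert_M^2.
\]
\end{enumerate}
Moreover, (\ref{eq:acc}) implies that $\hat w_t\ge e^{-\ve}w(Y_t)$.
\end{lem}

The second lemma is the standard regret bound for matrix mirror descent \cite{TRW,AK}.

\begin{lem}\label{lem:regret}
The iterates satisfy
\[
\lambda_{\max}\Big(\sum_{t=0}^{T-1}G(\hat w_t)\Big)\le\frac{\log k}\ve+(1+\ve)\sum_{t=0}^{T-1}\frac{\langle X_t,G(\hat w_t)\rangle}{\Tr[X_t]}.
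\]
\end{lem}

\section{Self-consistent estimator}\label{sec:est}

To use Lemma \ref{lem:regret}, we must bound $\langle X_t,G(w)\rangle$. The self-consistent equation only controls the trace estimate $\langle Z_t,G(w)Z_t\rangle$. This estimate is unbiased for fixed $w$, but our weights were chosen to make it small.

\subsection{Bias bound}

\begin{lem}\label{lem:stein}
Let $X\succ0$, and let the columns $z_1,\ldots,z_s$ of $Z$ be independent with law $\mathcal N(0,X/s)$. Let $w=w(Y(Z))$. Then
\[
\E\,\langle X,G(w)\rangle\le\Big(1+\frac{2p}s\Big)\,\E\,\langle Z,G(w)Z\rangle.
\]
\end{lem}

\begin{rem}
The proof holds for every $s\ge1$. Thus even a single probe loses only a logarithmic factor. With the choice (\ref{eq:params}), the factor is at most $1+\ve$.
\end{rem}

\begin{proof}
Let $Y=Y(Z)$ have columns $y_1,\ldots,y_s$, and let $M=M(w)$. View the Hessian $\cH=\nabla^2\Phi_Z(Y)$ as an $s\times s$ array of $n\times n$ blocks. By the implicit function theorem, the map $Z\mapsto A_0Y(Z)$ is smooth, and
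\[
\frac{\partial(A_0y_j)}{\partial z_l}=A_0\,(\cH^{-1})_{jl}\,A_0^\top.
\]
These derivatives are uniformly bounded, since $\cH\succeq\Id_s\otimes M$ and $G(w)\preceq\Id$. We may therefore integrate by parts in each Gaussian vector $z_j$:
\begin{equation}\label{eq:ibp}
\E\,\langle Z,G(w)Z\rangle=\sum_{j=1}^s\E\big[z_j^\top A_0y_j\big]=\E\,\Big\langle X,\ A_0\Big[\frac1s\sum_{j=1}^s(\cH^{-1})_{jj}\Big]A_0^\top\Big\rangle.
\end{equation}
The Schur complement formula gives $(\cH^{-1})_{jj}\succeq(\cH_{jj})^{-1}$. Together with the operator convexity of inversion, this yields
\begin{equation}\label{eq:jensen}
\frac1s\sum_j(\cH^{-1})_{jj}\succeq\Big(\frac1s\sum_j\cH_{jj}\Big)^{-1}.
\end{equation}

Now apply Lemma \ref{lem:weights}(c) to a direction whose only nonzero column is the $j$-th. By the Cauchy-Schwarz inequality,
\[
\cH_{jj}\preceq M+2p\sum_i\pi_i\,\frac{\Vert A_iy_j\Vert^2}{\rho_i+\zeta}\,C_i.
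\]
For each $i$, the fractions sum over $j$ to at most $1$, because $\sum_j\Vert A_iy_j\Vert^2=\rho_i$. Hence
\[
\frac1s\sum_j\cH_{jj}\preceq M+\frac{2p}s\,C(\pi)\preceq\Big(1+\frac{2p}s\Big)M.
\]
Substituting into (\ref{eq:jensen}) and then (\ref{eq:ibp}) completes the proof.
\end{proof}

Next we show that the trace estimate is small unless $Y(Z)$ is a dual certificate.

\begin{lem}\label{lem:train}
Let $Y=Y(Z)$ and $w=w(Y)$. If $\rho_0(Y)\le\sum_a\max_{i\in S_a}\rho_i(Y)+\ve$, then
\[
\langle Z,G(w)Z\rangle\le\tfrac12\Vert Z\Vert_\Fr^2+2\ve.
\]
\end{lem}

\begin{proof}
Let $\ell:=\langle Z,G(w)Z\rangle=\langle Z,A_0Y\rangle$. Pairing (\ref{eq:scf}) with $Y$ and using Lemma \ref{lem:weights}(b), we find that $\ell=\rho_0+\sum_{i\ge1}w_i\rho_i\ge2\rho_0-2\ve$. Therefore
\[
\ell\le\tfrac14\Vert Z\Vert_\Fr^2+\rho_0\le\tfrac14\Vert Z\Vert_\Fr^2+\tfrac12\ell+\ve,
\]
which rearranges to the claim.
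\end{proof}

\subsection{Implementation}\label{sec:impl}

Lemma \ref{lem:stein} concerns the exact minimizer, and it transfers to $\hat w_t$ only because every weight is computed to small relative error. We therefore need a method that converges linearly. The following lemma compares the Bregman divergence of $\Phi_Z$ with the function $\cD$ of Definition \ref{def:oracle}. It is proved in Appendix \ref{app:impl}.

\begin{lem}\label{lem:compare}
Fix $Y$. Define $\cD$ using $w=w(Y)$ and $\theta_a=6N_a$, and let
\[
D(\Delta):=\Phi_Z(Y+\Delta)-\Phi_Z(Y)-\langle\nabla\Phi_Z(Y),\Delta\rangle.
\]
\begin{enumerate}
\item[(a)] If $\Delta$ has columns $\Delta_1,\ldots,\Delta_s$, then $D(\Delta)\ge\frac1{4s}\sum_j\cD(\Delta_j)$.
\item[(b)] If $\gamma=1/(100p)$, then $D(\gamma ye_j^\top)\le\gamma\,\cD(y)$ for all $y\in\R^n$ and all $j$.
\end{enumerate}
\end{lem}

One \textbf{\emph{refinement step}} proceeds as follows. Let $b_1,\ldots,b_s$ be the columns of $-\nabla\Phi_Z(Y)$. Call the oracle with each $b_j$, and select the index $j$ and output $y$ for which $b_j^\top y-\cD(y)$ is largest. If that value is positive, replace $Y$ by $Y+\gamma ye_j^\top$.

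\begin{lem}\label{lem:refine}
Let $\Gamma:=\Phi_Z(Y)-\min\Phi_Z$, and suppose that $\Gamma\ge4s^2\iota$. A refinement step with an $\alpha$-approximate oracle decreases $\Phi_Z$ by at least $\Gamma/(400\alpha ps^2)$.
\end{lem}

\begin{proof}
Let $\Delta=Y(Z)-Y$ and $t=1/(4s)$. By Lemma \ref{lem:compare}(a),
\[
\Gamma=\sum_jb_j^\top\Delta_j-D(\Delta)\le\sum_j\big[b_j^\top\Delta_j-t\,\cD(\Delta_j)\big].
\]
Some term of the last sum is at least $\Gamma/s$. For that index, (\ref{eq:Dfacts}) gives $b_j^\top(t\Delta_j)-\cD(t\Delta_j)\ge\Gamma/(4s^2)$. The selected pair thus has $b_j^\top y-\cD(y)\ge\Gamma/(4\alpha s^2)$. By Lemma \ref{lem:compare}(b), the objective decreases by at least $\gamma$ times this quantity.
\end{proof}

What remains is to track the tolerances, which we also do in Appendix \ref{app:impl}.

\begin{prop}\label{prop:impl}
With probability at least $1-\delta/2$, condition (\ref{eq:acc}) can be met at every step using a total of $\tilde O(\alpha)$ oracle calls, $\tilde O(1)$ linear solves, and $\tilde O(\alpha)$ products with each $A_i$ and $A_i^\top$. The oracle tolerance is $\iota=2^{-\tilde O(1)}$, and the linear solves may have relative error $2^{-\tilde O(1)}$ in the energy norm.
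\end{prop}

\section{Convergence theorem and proof}\label{sec:conv}

\begin{thm}\label{thm:conv}
Suppose that (\ref{eq:acc}) holds at every step with probability at least $1-\delta/2$. Then with probability at least $1-\delta$, the algorithm of Section \ref{sec:overview} returns either $Y$ with $\cR(Y)<1$, or $w\in\cW$ with
\[
C(w)\succeq(1-32\ve)B.
\]
\end{thm}

\begin{rem}
No norm of $B$ or of any $C_i$ enters the statement or the parameters (\ref{eq:params}). An individual $\hat w_t$ need not be close to feasible. As in \cite{CL}, the errors of the estimator are averaged over the trajectory by a martingale argument.
\end{rem}

\begin{proof}
Let $\cF_{t-1}$ be generated by all randomness used before step $t$, and write $\E_t$ for the conditional expectation given $\cF_{t-1}$. The matrix $X_t\succeq\Id$ is measurable with respect to $\cF_{t-1}$. With $w_t:=w(Y_t)$, define
\[
g_t:=\frac{\langle X_t,G(w_t)\rangle}{\Tr[X_t]},\qquad\ell_t:=\frac{\langle Z_t,G(w_t)Z_t\rangle}{\Tr[X_t]},\qquad\nu_t:=\frac{\Vert Z_t\Vert_\Fr^2}{\Tr[X_t]}.
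\]
Then $g_t\in[0,1]$ and $\ell_t\le\nu_t$. Moreover $\E_t[\nu_t]=1$ and $\E_t[(\nu_t-1)^2]\le2/s$. Let $\chi_t$ be the indicator of the event
\[
\rho_0(Y_t)>\sum_a\max_{i\in S_a}\rho_i(Y_t)+\ve.
\]

If $\chi_t=0$, then Lemma \ref{lem:train} and $\Tr[X_t]\ge1$ give $\ell_t\le\frac12\nu_t+2\ve$. If $\chi_t=1$, we use $\ell_t\le\nu_t$ and the inequality $\nu\le2+\frac14(\nu-1)^2$. In both cases,
\[
\ell_t\le\tfrac12\nu_t+2\ve+\chi_t+\tfrac18(\nu_t-1)^2.
\]
Applying Lemma \ref{lem:stein} conditionally, we obtain
\[
\E_t[g_t]\le(1+\ve)\Big(\frac12+2\ve+\frac1{4s}+\E_t[\chi_t]\Big)\le\frac12+3\ve+2\,\E_t[\chi_t].
\]
Thus $g_t-2\chi_t$ takes values in $[-2,1]$ and has conditional mean at most $\frac12+3\ve$. By the Azuma-Hoeffding inequality,
\begin{equation}\label{eq:azuma}
\frac1T\sum_{t=0}^{T-1}(g_t-2\chi_t)\le\frac12+4\ve
\end{equation}
fails with probability at most $\exp(-2\ve^2T/9)\le\delta/2$.

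Assume now that (\ref{eq:azuma}) holds and that (\ref{eq:acc}) holds at every step. If some $\chi_t=1$, then (\ref{eq:acc}) implies $\cR(\hat Y_t)<1$. So if the algorithm finds no certificate, then every $\chi_t$ vanishes, and the average of the $g_t$ is at most $\frac12+4\ve$. Lemmas \ref{lem:gain} and \ref{lem:weights} give $G(\hat w_t)\preceq e^\ve G(w_t)$. By the convexity of $G$ and Lemma \ref{lem:regret},
\[
\lambda_{\max}(G(\overline w))\le\frac{\log k}{\ve T}+(1+\ve)e^\ve\Big(\frac12+4\ve\Big)\le\frac12+7\ve.
\]
Lemma \ref{lem:gain} then gives $C(\overline w)\succeq(1-28\ve)B$. Finally, $\overline w/(1+3\ve)\in\cW$ by Lemma \ref{lem:weights}(a), and $(1-28\ve)/(1+3\ve)\ge1-32\ve$.
\end{proof}

\section{Eigenvalue optimization}\label{sec:search}

Applying Theorem \ref{thm:conv} to $\lambda B$ gives a \textbf{\emph{test}} at level $\lambda$. It returns either $Y$ with $\cR(Y)<\lambda$, or $w\in\cW$ with $C(w)\succeq(1-32\ve)\lambda B$. From now on, an oracle is understood to accept any positive multiple of $B$.

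\begin{thm}\label{thm:main}
Given an $\alpha$-approximate rank-one oracle, an $\ve$-solution of (\ref{eq:opt}) can be computed with probability at least $1-\delta$ using $\tilde O(\alpha)$ oracle calls, $\tilde O(1)$ linear solves, and $\tilde O(\alpha)$ products with each $A_i$ and $A_i^\top$. The matrix $Y$ has $\tilde O(1)$ columns.
\end{thm}

\begin{proof}
Suppose that we know some $\lambda_0\ge2\lambda_\star$. Test the levels $\lambda_0(1+\ve)^{-j}$, $j=0,1,\ldots$, until weights are returned. This cannot happen at $j=0$, and it must happen once the level is at most $\lambda_\star$. If $\lambda$ is the last level, the last two tests supply $w$ and $Y$ with
\[
C(w)\succeq(1-32\ve)\lambda B,\qquad\cR(Y)<(1+\ve)\lambda.
\]
This is a $50\ve$-solution, found in $O(\ve^{-1}\log(\lambda_0/\lambda_\star))$ tests.

To find $\lambda_0$, let $\beta:=\Tr[A_0C(\one)^{-1}A_0^\top]$. We have $B\preceq\beta\,C(\one)$ and $\one/m\in\cW$, so $\lambda_\star\ge1/(m\beta)$. We also have $\lambda_\star B\preceq C(\one)$, so $\lambda_\star\le n/\beta$. A Gaussian trace estimator with $O(\log(1/\delta))$ linear solves gives $\hat\beta\in[\beta/2,2\beta]$. Then $\lambda_0=4n/\hat\beta$ lies in $[2\lambda_\star,8mn\lambda_\star]$. The theorem follows from Proposition \ref{prop:impl}, after rescaling $\ve$ and taking a union bound over the tests.
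\end{proof}

\section{Graph Laplacians}\label{sec:graph}

Let the indices $i$ be the edges $\{u,v\}$ of a connected multigraph, with $A_iy=\sqrt{c_i}\,(y_u-y_v)$ for coefficients $c_i>0$. We allow two kinds of target. Either $B$ is the Laplacian of a second weighted graph on the same vertices, whose edges we include in the count $m$ in running times, or $B$ is the \textbf{\emph{variance form}} of a probability vector $\mu$:
\[
y^\top By=\min_{t\in\R}\sum_v\mu_v(y_v-t)^2.
\]
All of these forms are invariant under constant shifts. We fix $y=0$ at one vertex, so that $C(\one)\succ0$. We assume that all nonzero input numbers lie in $[1/U,U]$, and in this section $\tilde O$ also hides powers of $\log U$.

\begin{thm}\label{thm:graph}
Suppose that either
\begin{enumerate}
\item[(i)] there is a single block, or
\item[(ii)] each block consists of edges that have a common endpoint and a common coefficient.
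\end{enumerate}
Then an $\ve$-solution of (\ref{eq:opt}) can be computed in time $\tilde O(m^{1+o(1)})$, with probability at least $1-\delta$.
\end{thm}

We implement the oracle by the following consequence of the minimum-cost flow algorithm of \cite{CKLPPS}. It is proved in Appendix \ref{app:flow}.

\begin{lem}\label{lem:flow}
Let $F$ and $F'$ be lists of ordered pairs of vertices, of total length $m'$, and define
\[
\cQ(y)=\sum_{(u,v)\in F}h_{uv}(y_u-y_v-\theta_{uv})_+^2,\qquad
\cK=\{y\,:\,y_u-y_v\le d_{uv}\text{ for }(u,v)\in F'\}.
\]
Suppose that each $h_{uv},\theta_{uv},d_{uv}$ lies in $\{0\}\cup[2^{-L},2^L]$, and that all differences $y_u-y_v$ are at most $2^L$ on $\cK$. Suppose that $\one^\top b=0$, $\Vert b\Vert_1\le2^L$, and $V':=\max_{\cK}\{b^\top y-\cQ(y)\}\ge2^{-L}$. Then we can find $y\in\cK$ with $b^\top y-\cQ(y)\ge V'/64$ in time $(m')^{1+o(1)}L^{O(1)}$, with high probability.
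\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:graph}]
The form $\Vert y\Vert_{M(w)}^2$ is a Laplacian form. In the variance case this holds after adding one vertex for the variable $t$ and minimizing over it. Linear solves therefore take time $\tilde O(m)$ \cite{ST}, and products with all the $A_i$ take time $O(m)$. Also, $\Vert y\Vert_{M(w)}^2$ can be written as in Lemma \ref{lem:flow}, with two arcs per edge. By Theorem \ref{thm:main}, it remains to supply an oracle with $\alpha=O(1)$. We extend $b$ to the grounded vertex so that its entries sum to zero.

In case (i), (\ref{eq:Dfacts}) lets us try $O(\log(1/\zeta))$ values $\overline V$, one of which lies in $[V,2V]$, and keep the best result. For that value, $\Vert y_\star\Vert_1\le\theta_1+\overline V{}^{1/2}$, where $\Vert\cdot\Vert_1$ is the seminorm of the single block. This inequality is a system of difference constraints, which we take as $\cK$. With $\cQ(y)=\Vert y\Vert_{M(w)}^2$ we have $V'\ge V$, so Lemma \ref{lem:flow} gives $y$ with
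\[
b^\top y-\Vert y\Vert_{M(w)}^2\ge V/64,\qquad(\Vert y\Vert_1-\theta_1)_+^2\le2V.
\]
For $t=1/256$, it follows that $b^\top(ty)-\cD(ty)\ge tV/64-2t^2V=2^{-15}V$.

In case (ii), let block $a$ have common endpoint $u$ and coefficient $c$. Add two vertices $a^+,a^-$, and impose $y_{a^-}\le y_v\le y_{a^+}$ for the other endpoint $v$ of each edge in the block. Replace $(\Vert y\Vert_a-\theta_a)_+^2$ by
\[
c\,(y_{a^+}-y_u-\theta_a/\sqrt c)_+^2+c\,(y_u-y_{a^-}-\theta_a/\sqrt c)_+^2.
\]
After minimizing over the added variables, the resulting $\cQ$ lies between $\cD$ and $2\cD$. Testing at $y_\star/2$ shows that $V'\ge V/2$, so Lemma \ref{lem:flow} gives $\alpha=128$.

Finally we check that $L=\tilde O(1)$ suffices. The levels $\lambda$ and their inverses are polynomially bounded in $m$ and $U$. Refinement starts at $Y=0$ and never increases $\Phi_Z$, and $\Vert Z\Vert_\Fr\le2^{\tilde O(1)}$ by Appendix \ref{app:impl}. Hence $\Vert b\Vert_1$, $\theta_a$, and $V$ are at most $2^{\tilde O(1)}$, while $\theta_a\ge\sqrt\zeta$ and $V\ge\iota$. Since $\Vert y_\star\Vert_{M(w)}^2\le V$ and the graph is connected, all entries of $y_\star$ are at most $2^{\tilde O(1)}$ in magnitude. We may thus add constraints that bound the difference between each vertex and the grounded one.
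\end{proof}

Let $\mathcal L(x)$ denote the Laplacian with edge weights $x\ge0$.

\begin{cor}\label{cor:graph}
On a connected graph, the following can be computed in time $\tilde O(m^{1+o(1)})$, with probability at least $1-\delta$.
\begin{enumerate}
\item[(a)] For edge lengths $l_e$, a $(1+\ve)$-approximation to the \emph{fastest mixing Markov process}, which maximizes $\lambda_2(\mathcal L(x))$ subject to $\sum_el_e^2x_e\le1$.
\item[(b)] A $(1+\ve)$-approximation to the \emph{maximum variance unfolding}, which maximizes the variance of vectors $(y_v)$ subject to $\Vert y_u-y_v\Vert\le l_{uv}$ on the edges. The vectors have dimension $\tilde O(1)$.
\item[(c)] For edge costs and a given Laplacian $B$, weights $x$ with $\mathcal L(x)\succeq B$ whose cost is within a factor $1+\ve$ of the minimum.
\item[(d)] For a positive distribution $\mu$, a $\mu$-reversible Markov chain $P$ on the graph whose gap $1-\lambda_2(P)$ is within a factor $2+\ve$ of the maximum.
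\end{enumerate}
\end{cor}

\begin{proof}
For (a) and (b), use case (i) with $c_e=l_e^{-2}$, $x_e=c_ew_e$, and the uniform variance form. The rows of $Y$, rescaled so that $\max_e\rho_e(Y)=1$, give the embedding. For (c), take $c_e$ to be the inverse cost and $x_e=c_ew_e/\lambda$.

For (d), reversible chains correspond to weights $x_{uv}=\mu_uP_{uv}$ with $\sum_{e\ni u}x_e\le\mu_u$. The gap is the largest $\lambda$ with $\mathcal L(x)\succeq\lambda B$, where $B$ is the variance form of $\mu$. Subdivide each edge. Place the half-edges at $u$ in one block, with coefficient $\mu_u$, and give the midpoints zero mass. This is case (ii). If the two halves of $e$ receive conductances $x'$ and $x''$, then minimizing over the midpoint leaves the conductance $x'x''/(x'+x'')\le\min(x',x'')$. So an $\ve$-solution yields a chain with gap at least $\lambda$. Conversely, assigning $x_e$ to both halves shows that $\lambda_\star$ is at least half of the optimal gap. Now rescale $\ve$.
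\end{proof}

\section{General matrices}\label{sec:general}

\subsection{Number of linear solves}\label{sec:solves}

Given $b\ne0$ and matrices $Q_i\succeq0$ with a positive definite sum, \textbf{\emph{block $\ell_\infty$ regression}} is the problem
\begin{equation}\label{eq:reg}
\omega:=\min_{b^\top y=1}\ \max_i\Vert y\Vert_{Q_i}.
\end{equation}
When each $Q_i$ has rank one, it is ordinary $\ell_\infty$ regression. For this problem, a linear solve is a system in a positive combination of the $Q_i$.

\begin{thm}\label{thm:solves}
Let $r=1$.
\begin{enumerate}
\item[(a)] Suppose that (\ref{eq:reg}) with $m+1$ matrices can be solved to within a constant factor using $K\ge1$ linear solves. Then an $\ve$-solution of (\ref{eq:opt}) can be found using $\tilde O(K)$ linear solves, with probability at least $1-\delta$.
\item[(b)] One can take $K=O(m^{1/3}\log^2(2m))$.
\item[(c)] Conversely, an $\ve$-solution of (\ref{eq:opt}) with $C_i=Q_i$ and $B=bb^\top$ gives a $(1+\ve)$-approximate solution of (\ref{eq:reg}).
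\end{enumerate}
\end{thm}

\begin{proof}
For (a), guess $\overline V\in[V,2V]$ as before, and let
\[
Q_0=M(w)/\overline V,\qquad Q_i=C_i/(\theta_1+\overline V{}^{1/2})^2.
\]
By (\ref{eq:Dfacts}), $\max_i\Vert y_\star\Vert_{Q_i}\le1$, and $b^\top y_\star\ge V$. After rescaling, an $\alpha'$-approximate solution of (\ref{eq:reg}) gives $y$ with $\max_i\Vert y\Vert_{Q_i}\le1$ and $b^\top y\ge V/\alpha'$. Then $\cD(y)\le2\overline V\le4V$. For $t=1/(8\alpha')$ we obtain $b^\top(ty)-\cD(ty)\ge V/(4\alpha')^2$. This is a rank-one oracle with $\alpha=O(1)$, and Theorem \ref{thm:main} applies.

Part (b) is the width-reduction method of \cite{CKMST,CMMP}. We include a proof for our setting in Appendix \ref{app:reg}.

For (c), note that $\lambda_\star\le\omega^2$, since $\lambda_\star\le\cR(y)$ for every vector $y$. Given $Y$, let $y=YY^\top b/\Vert Y^\top b\Vert^2$. Then $b^\top y=1$, and
\[
\max_i\Vert y\Vert_{Q_i}^2\le\cR(Y)\le(1+\ve)\omega^2.\qedhere
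\]
\end{proof}

\subsection{Number of matrix-vector products}

\begin{thm}\label{thm:matvec}
Let $B=\Id$. Suppose that we know a bound $\Lambda\ge\max_{w\in\cW}\Vert C(w)\Vert$, and let $\kappa:=\Lambda/\lambda_\star$. With probability at least $1-\delta$, an $\ve$-solution of (\ref{eq:opt}) can be computed using $\tilde O(\sqrt\kappa)$ products with each $C_i$, where $\tilde O$ also hides powers of $\log\kappa$.
\end{thm}

\begin{proof}
Run the search of Theorem \ref{thm:main} from $\lambda_0=2\Lambda$. Each tested level satisfies $\lambda\ge\lambda_\star/2$. At that level, Lemma \ref{lem:weights}(a) and (c) give
\[
\lambda\Id\preceq M(w(Y))\preceq(\lambda+2\Lambda)\Id,\qquad\lambda\Id\preceq\nabla^2\Phi_Z(Y)\preceq2p(\lambda+2\Lambda)\Id
\]
for all $Y$. We replace the refinement steps by accelerated gradient descent, which reduces $\Phi_Z-\min\Phi_Z$ by a factor $\eta$ in $O(\sqrt{p\kappa}\,\log(p\kappa/\eta))$ iterations \cite{Nesterov}. Each gradient needs $s$ products with each $C_i$. The same method performs the linear solves. The tolerances in Appendix \ref{app:impl} are all $2^{-\tilde O(1)}$, which gives the claim.
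\end{proof}

\begin{rem}
For $m=1$, the problem is to estimate the smallest eigenvalue of $C_1$ to relative accuracy. The lower bound of \cite{BHSW} for that task shows that the exponent $1/2$ cannot be improved by algorithms that access $C_1$ only through products.
\end{rem}

\appendix
\part*{Appendices}

\section{Proofs for elementary facts (Section \ref{sec:elem})}\label{app:elem}

\begin{proof}[Proof of Lemma \ref{lem:weights}]
On each block, $\pi$ has unit norm in $\ell_{p/(p-1)}$. Thus $\pi_i\le1$, and $\sum_{i\in S_a}\pi_i\le m^{1/p}\le e^\ve$ by H\"older's inequality. Since $e^\ve+m\zeta\le1+3\ve$, this proves (a). For (b), observe that
\[
\sum_{i\in S_a}\pi_i(\rho_i+\zeta)=N_a^2\ge\max_{i\in S_a}\rho_i,\qquad\zeta\sum_{i=1}^m\pi_i\le\ve.
\]

For (c), let $d_i=\langle A_iY,A_i\Delta\rangle$. The chain rule gives
\[
\nabla^2\Phi_Z(Y)[\Delta,\Delta]=\Vert\Delta\Vert_M^2+2\,d^\top\nabla^2\Psi(\rho)\,d.
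\]
The Hessian of $\Psi$ is positive semidefinite and block diagonal. Its block on $S_a$ is
\[
(p-1)\Big[\mathrm{diag}\Big(\frac{\pi_i}{\rho_i+\zeta}\Big)-\frac{\pi\pi^\top}{N_a^2}\Big].
\]
Dropping the rank-one term gives the middle inequality. The last follows from $d_i^2\le\rho_i\Vert A_i\Delta\Vert_\Fr^2$.

Finally, under (\ref{eq:acc}), each $\log(\rho_i+\zeta)$ changes by at most $\ve/(4p)$ between $Y_t$ and $\hat Y_t$. So does each $\log N_a^2$. By (\ref{eq:weights}), each $\log\pi_i$ changes by at most $\ve/2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:regret}]
For $0\preceq G\preceq\Id$ we have $e^{\ve G}\preceq\Id+\ve(1+\ve)G$. By the Golden-Thompson inequality,
\[
\log\Tr[X_{t+1}]\le\log\Tr[X_t]+\ve(1+\ve)\frac{\langle X_t,G(\hat w_t)\rangle}{\Tr[X_t]}.
\]
Sum over $t$, and use $\Tr[X_0]=k$ and $\log\Tr[X_T]\ge\ve\,\lambda_{\max}(\sum_tG(\hat w_t))$.
\end{proof}

\section{Proofs for the implementation (Section \ref{sec:impl})}\label{app:impl}

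\begin{proof}[Proof of Lemma \ref{lem:compare}]
Unprimed quantities are evaluated at $Y$, and $M=M(w(Y))$.

(a) The convexity of $\Psi$ gives $\Psi(\rho')\ge\Psi(\rho)+w^\top(\rho'-\rho)$, which implies
\begin{equation}\label{eq:lower1}
D(\Delta)\ge\tfrac12\Vert\Delta\Vert_M^2.
\end{equation}
Next, $\Phi_Z$ is the sum of a convex quadratic and the convex functions $\frac12N_a^2$. So $D(\Delta)\ge\sum_aD_a(\Delta)$, where $D_a\ge0$ is the Bregman divergence of $\frac12N_a^2$. Let $d_a=\max_{i\in S_a}\Vert A_i\Delta\Vert_\Fr$. Since $\Vert A_iY\Vert_\Fr\le N_a$ and $\sum_{i\in S_a}\pi_i\le2$, the value of $N_a$ at $Y+\Delta$ is at least $d_a-N_a$, and the linear term of $D_a$ satisfies
\[
\Big|\sum_{i\in S_a}\pi_i\langle A_iY,A_i\Delta\rangle\Big|\le2d_aN_a.
\]
If $d_a\ge6N_a$, it follows that
\[
D_a(\Delta)\ge\tfrac12(d_a-N_a)^2-\tfrac12N_a^2-2d_aN_a=\tfrac12d_a(d_a-\theta_a).
\]
Thus $D(\Delta)\ge\frac12\sum_a(d_a-\theta_a)_+^2$. Averaging with (\ref{eq:lower1}) gives $D(\Delta)\ge\frac14\cD(\Delta_j)$ for every $j$, which implies (a).

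(b) Let primes denote values at a point of the segment from $Y$ to $Y+\gamma ye_j^\top$. We claim that
\begin{equation}\label{eq:claim}
\Vert y\Vert_{M(w')}^2\le8\,\cD(y).
\end{equation}
Given this, Taylor's theorem and Lemma \ref{lem:weights}(c) yield $D(\gamma ye_j^\top)\le8p\gamma^2\cD(y)\le\gamma\,\cD(y)$. To prove (\ref{eq:claim}), we consider each block separately.

Suppose first that $\Vert y\Vert_a>2\theta_a$. Then
\[
\sum_{i\in S_a}\pi_i'\Vert A_iy\Vert^2\le2\Vert y\Vert_a^2\le8(\Vert y\Vert_a-\theta_a)^2,
\]
and the remaining part $\zeta$ of each $w_i'$ is at most $w_i$.

Suppose instead that $\Vert y\Vert_a\le2\theta_a=12N_a$. Each $x_i$ in the block moves by at most $\gamma\Vert y\Vert_a\le0.12N_a/p$. Since $m^{1/(2p)}\le2$, the norm $N_a$ moves by at most $0.24N_a/p$. If $x_i\ge N_a/4$, then
\[
\pi_i'\le\Big(\frac{1+0.48/p}{1-0.24/p}\Big)^{2p}\pi_i\le5\pi_i.
\]
If $x_i<N_a/4$, then $x_i'/N_a'\le1/2$, and so $\pi_i'\le4^{1-p}\le\zeta$. Either way $w_i'\le5w_i$. Summing over the blocks proves (\ref{eq:claim}).
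\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:impl}]
We have $\Vert X_t\Vert\le e^{\ve T}$. By Markov's inequality, with probability at least $1-\delta/4$, every $\Vert\Omega_t\Vert_\Fr^2$ is at most $4Tks/\delta$. On that event all $\Vert Z_t\Vert_\Fr$ are at most a known number $\bar z\ge1$ with $\log\bar z=\tilde O(1)$. We reserve the remaining $\delta/4$ for failures of randomized subroutines.

Fix $t$ and drop it from the notation. Let $M_1=M(\one)$ and $\tau:=\ve\zeta^2/(12p\bar z)$. Every weight vector (\ref{eq:weights}) satisfies $M(w)\succeq B+\zeta C(\one)\succeq\zeta M_1$. By (\ref{eq:scf}), $\Vert Y\Vert_{M(w)}^2=\langle Z,G(w)Z\rangle\le\bar z^2$, so $\Vert Y\Vert_{M_1}\le\bar z/\sqrt\zeta$. If $\Vert\hat Y-Y\Vert_{M_1}\le\tau$, then by the Cauchy-Schwarz inequality,
\[
\sum_{i=0}^m|\rho_i(\hat Y)-\rho_i(Y)|\le\tau\big(2\Vert Y\Vert_{M_1}+\tau\big)\le\frac{3\tau\bar z}\zeta=\frac{\ve\zeta}{4p}.
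\]
It therefore suffices to reach distance $\tau$. There are two sources of error.

First, we compute $\hat Z$ in place of $Z$. The function $\Phi_Z$ is $1$-strongly convex in the norm of $B+\zeta C(\one)$, which gives
\[
\Vert Y(\hat Z)-Y(Z)\Vert_{M_1}\le\zeta^{-1/2}\Vert\hat Z-Z\Vert_\Fr.
\]
So we need $\Vert\hat Z-Z\Vert_\Fr\le\sqrt\zeta\,\tau/2$. The exponent of $X_t^{1/2}$ has norm at most $\ve T=\tilde O(1)$, so a Taylor polynomial of degree $\tilde O(1)$ achieves this. Each product with the exponent takes at most $T$ linear solves. A solve with relative error $\eta$ in the energy norm gives $G(w)z$ to within $\eta\Vert z\Vert$. The evaluation of the polynomial amplifies such errors by at most $2^{\tilde O(1)}$.

Second, we minimize $\Phi_{\hat Z}$ approximately. By strong convexity, an objective gap of $\zeta\tau^2/8$ implies distance at most $\tau/2$ from $Y(\hat Z)$. At the initial point $0$, the gap is at most $\frac12\Vert\hat Z\Vert_\Fr^2$, because $\Psi$ is increasing. With $\iota=\zeta\tau^2/(32s^2)$, Lemma \ref{lem:refine} shows that $O(\alpha ps^2\log(\bar z/(\zeta\tau)))=\tilde O(\alpha)$ refinement steps suffice. Each step makes $s$ oracle calls and $O(s)$ products with each $A_i$ and $A_i^\top$.
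\end{proof}

\section{Proof for the flow subroutine (Section \ref{sec:graph})}\label{app:flow}

We use the following published results. On a digraph with $m'$ arcs and integer costs, capacities, and demands of magnitude at most $2^L$, an exact minimum-cost flow can be computed in time $(m')^{1+o(1)}L^{O(1)}$ with high probability \cite{CKLPPS}. Optimal dual potentials are then given by shortest path distances in the residual graph, which can be computed within the same bound \cite{BNW}.

\begin{proof}[Proof of Lemma \ref{lem:flow}]
Round each nonzero $h_{uv}$ up, and each nonzero $\theta_{uv}$ and $d_{uv}$ down, to a power of two. This increases $\cQ$ and shrinks $\cK$, so it suffices to treat the rounded problem. If $y_\star$ is the original maximizer, then $y_1=y_\star/2$ is feasible for the rounded problem and has value at least $V'/2$. From now on, $\cQ$ and $\cK$ refer to the rounded data.

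For an integer $J\ge L$, define
\[
\phi(t):=\sum_{j=-J}^J2^j(t-2^j)_+.
\]
Then
\[
\tfrac18t_+^2-4^{-J}\le\phi(t)\le2t_+^2\qquad\text{for }t\le2^{J+1}.
\]
The upper bound is a geometric sum. For the lower bound when $t\ge2^{1-J}$, keep the term with $t/4<2^j\le t/2$. For smaller $t$ the left side is negative.

Round $b$ to a vector $b'$ of multiples of $2^{-J}$ with $\one^\top b'=0$, and solve the linear program
\begin{equation}\label{eq:lp}
\max_{y\in\cK}\ \ b'^\top y-\sum_{(u,v)\in F}h_{uv}\,\phi(y_u-y_v-\theta_{uv}).
\end{equation}
For a suitable $J=O(L+\log m')$, the rounding of $b$ and the terms $4^{-J}$ contribute a total error of at most $V'/16$ anywhere on $\cK$. The point $y_1/2$ shows that the value of (\ref{eq:lp}) is at least $V'/4-V'/16$. Hence its maximizer $y$ satisfies $b^\top y-\frac18\cQ(y)\ge V'/8$. Since $\cQ(y/8)\le\cQ(y)/64$, the point $y/8\in\cK$ has value at least $V'/64$.

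It remains to solve (\ref{eq:lp}). Each term $\sigma(y_u-y_v-c)_+$ equals $\max_{0\le f\le\sigma}f\cdot(y_u-y_v-c)$. So (\ref{eq:lp}) is the dual of a minimum-cost flow problem with net outflows $b'$, having one arc of capacity $\sigma$ and cost $c$ for each such term. Each constraint of $\cK$ contributes an uncapacitated arc of cost $d_{uv}$. All costs are nonnegative, so some optimal flow is acyclic and carries at most $\Vert b'\Vert_1$ on each arc. We may therefore give the uncapacitated arcs capacity $\Vert b'\Vert_1+1$. By complementary slackness with that flow, every optimal potential still lies in $\cK$. There are $O(m'J)$ arcs, and all data are dyadic rationals with $O(J)$ bits, so the results quoted above apply after scaling.
\end{proof}

\section{Proof for block regression (Section \ref{sec:solves})}\label{app:reg}

\begin{proof}[Proof of Theorem \ref{thm:solves}(b)]
Let $q=m+1\ge2$ be the number of matrices, and write $|y|_i=\Vert y\Vert_{Q_i}$. One linear solve minimizes any positive combination of the $|y|_i^2$ subject to $b^\top y=1$. With unit coefficients, it determines $\omega$ to within a factor $\sqrt q$. We try $O(\log q)$ scalings, cap the number of steps for each, and keep the best output. So we may assume that $\frac12\le\omega\le1$.

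Let $R=\max(q^{1/3},20)$. Maintain weights $h_i$, initially $1$, with sum $S$. In each step, set $\tilde h_i=h_i+S/q$, and let $y$ minimize $\sum_i\tilde h_i|y|_i^2$ subject to $b^\top y=1$. The minimum $\cE$ satisfies $\frac14\le\cE\le2S$. There are two kinds of step.

If $\max_i|y|_i\le R$, we record $y$ and multiply each $h_i$ by $1+|y|_i/R$. By the Cauchy-Schwarz inequality, $S$ grows by at most $\sqrt{S\cE}/R\le2S/R$.

Otherwise, we choose $i$ with $|y|_i>R$ and add $\tilde h_i$ to $h_i$. Then $S$ grows by $\tilde h_i\le2S/R^2$, and $\tilde h_i$ at least doubles. For any $d$ with $b^\top d=0$, the old objective at $y+d$ is at least $\cE+\tilde h_i|d|_i^2$, by the optimality of $y$. The new minimum is therefore at least
\[
\cE+\tilde h_i\min_d\big(|d|_i^2+|y+d|_i^2\big)\ge\cE+\tfrac12\tilde h_iR^2\ge\cE\Big(1+\frac{R^2}{4q}\Big)\ge\cE\Big(1+\frac1{4R}\Big).
\]

We stop after $J=\lceil R\log(2q)\rceil$ recorded steps. Since $\cE$ never decreases, at any time the number $J'$ of other steps satisfies
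\[
\tfrac14\exp\Big(\frac{J'}{5R}\Big)\le\cE\le2S\le2q\exp\Big(\frac{2J}R+\frac{2J'}{R^2}\Big).
\]
As $R\ge20$, this forces $J'=O(R\log q)$, and hence $\log S=O(\log q)$ at the end. Each recorded step multiplies $h_i$ by at least $2^{|y|_i/R}$. So the average $\overline y$ of the recorded vectors satisfies $b^\top\overline y=1$ and
\[
|\overline y|_i\le\frac{R\log_2S}J=O(1)\quad\text{for every }i.
\]
Over all scalings, we have used $O(q^{1/3}\log^2q)$ linear solves.
\end{proof}

\end{document}
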